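# Regularity of Length Minimizers for Generic Rank Two Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the regularity problem for sub-Riemannian length minimizers when the distribution is generic. In rank at least three, generic smoothness is known. We treat the remaining case of rank two. First, for an open and dense set of distributions and every metric, all minimizers are $C^1$, with Hölder derivative, and agree with their tangent lines to order $3/2$ at every point. Second, in every dimension $n\ge4$ there is a nonempty open set of distributions for which, whatever the metric, the order $3/2$ is attained and some minimizer fails to be $C^2$ at an interior point. Nonsmooth minimizers therefore cannot be removed by perturbation. Both results rest on second order expansions, written with dual variables, for control variations that are not uniformly small.

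**MSC (2020)** 53C17, 49K15, 49N60

## 1. Introduction

Let $M$ be a smooth manifold of dimension $n\ge3$, and let $\Delta\subset TM$ be a smooth distribution of rank $m$, $2\le m<n$, with a smooth metric $|\cdot|$. In a local orthonormal frame $X_1,\dots,X_m$, the horizontal curves are the trajectories of
$$\dot q(s)=\sum_{i=1}^m u_i(s)X_i(q(s)),\tag{1.1}$$
and their length is $\int|u|\,ds$. A *minimizer* is a shortest horizontal curve between its endpoints, parametrized by arc length. A property is *generic* if it holds on an open and dense set for the Whitney $C^\infty$ topology.

The regularity of minimizers is a central problem of sub-Riemannian geometry [1, 2]. We consider its two generic forms.

**Problem I.** *Are all minimizers of a generic structure of class $C^1$?*

**Problem II.** *Are all minimizers of a generic structure smooth?*

For $m\ge3$ both answers are positive, because a generic structure has no abnormal minimizers (Chitour, Jean and Trélat [9]). For $m=2$, abnormal minimizers persist under perturbation (Montgomery [17], Liu and Sussmann [14]). To our knowledge, both problems were open for $m=2$ in general dimension.

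On the positive side, minimizers have no corners [11, 13]. They are $C^1$ in rank two and step at most four [3], and for analytic structures in dimension three [5]. These $C^1$ results do not cover generic distributions, whose step grows with $n$.

On the negative side, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo [8] found the first nonsmooth minimizer. Rossi, Schiavoni Piazza and Socionovo [20] obtained interior singularities and branching; on branching see also [16, 19]. Cavallucci, Le Donne and Nicolussi Golo [7] constructed minimizers whose controls are only Hölder continuous, including one with profile $t|t|^{1/2}$. These nonsmooth examples live in specially designed structures, and we know of no proof that any of them survives a perturbation.

In this paper we settle both problems in rank two. The answer to Problem I is yes in every dimension. The answer to Problem II is yes for $n=3$ and no for every $n\ge4$. We also determine the exact generic order of pointwise regularity, which is $3/2$.

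Our starting point is the method of Cui, Deng and Zhang [10] for optimal control on manifolds, whose Euclidean form is due to Lou [15]. They expand to second order along needle variations, express the linear terms by a first order dual equation, and cancel the quadratic terms by a second order dual equation. We apply this scheme to the component of the endpoint that an abnormal covector detects. We work in charts, so the curvature term of [10] does not appear.

Two changes are needed. For Problem I, the expansion must be quantitative in the oscillation of a control that is only measurable (Proposition 5.1). For Problem II, the Legendre coefficient vanishes at the singular point, and a cubic term of indefinite sign is as large as the quadratic one. We keep both, and use the second order dual variable to cancel the mixed term (Proposition 5.2), as in Jacobson's treatment of singular controls [4].

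We borrow two further ideas. Shortening a curve and then correcting its endpoint comes from [11, 13], and measuring the gain by an excess comes from [18]. Playing an endpoint identity against a length deficit is the method of [14] for regular abnormal curves; see [6] for a recent short-time minimality result.

Section 2 contains preliminaries, Section 3 the statements, and Section 4 two examples. The expansions are derived in Section 5, and the theorems are proved in Section 6.

## 2. Some preliminaries

From now on $m=2$. The letter $C$ denotes constants that may change from line to line.

### 2.1. Abnormal extremals

See [2] for the standard facts recalled here. Put $X_{12}=[X_1,X_2]$, $X_{iI}=[X_i,X_I]$ and $h_I(\lambda)=\langle\lambda,X_I\rangle$ for $\lambda\in T^*M$. The Hamiltonian fields satisfy $\vec h_ih_I=h_{iI}$ and $[\vec h_1,\vec h_2]=\vec h_{12}$.

A *lift* of a trajectory is a solution above it of
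$$\dot\lambda=u_1\vec h_1+u_2\vec h_2.\tag{2.1}$$
A nonzero lift with $h_1=h_2\equiv0$ is *abnormal*. A curve has *corank one* if it has an abnormal lift that is unique up to a factor. In that case the differential of the endpoint map has image $\ker\lambda$. By the maximum principle, a minimizer without abnormal lifts is smooth.

Let $\mathbf h=(h_{112},h_{212})$ and $S=(h_{ij12})_{i,j=1,2}$. The matrix $S$ is symmetric by the Jacobi identity. Along an abnormal lift with $|u|=1$, differentiation gives
$$h_{12}=0,\qquad \mathbf h\cdot u=0,\qquad\dot{\mathbf h}=Su\quad\text{a.e.}\tag{2.2}$$

On an interval where $\mathbf h\ne0$ we thus have $u=\pm\mathbf h^\perp/|\mathbf h|$, so $\lambda$ moves along one orbit of a smooth vector field. A minimizer is injective, so the sign is constant and $u$ is smooth there. Differentiating $\mathbf h\cdot u=0$ gives $\dot u=-S(u,u)\mathbf h/|\mathbf h|^2$, and hence
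$$|\ddot u|\le C(1+|\dot u|)/|\mathbf h|.\tag{2.3}$$

### 2.2. A normal form and two dual equations

Straightening a section of $\Delta$ gives local coordinates $(t,x,\zeta)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$ in which
$$\Delta=\{d\zeta=F(t,x,\zeta)\,dt\}=\operatorname{span}\{f,g\},\qquad f=\partial_t+F\cdot\partial_\zeta,\quad g=\partial_x.\tag{2.4}$$
This frame need not be orthonormal. For $p\in\mathbb R^{n-2}$ set
$$H=p\cdot F,\qquad\psi=H_x,\qquad D=\partial_t+F\cdot\partial_\zeta-H_\zeta\cdot\partial_p .$$
The commutator $[\partial_x,D]=\psi_p\cdot\partial_\zeta-\psi_\zeta\cdot\partial_p$ annihilates $\psi$, so $\partial_xD\psi=D\psi_x$.

Primes denote $d/dt$. Given $p_0$ and a continuous function $x(t)$, the state equation and the first order dual equation are
$$\zeta'=F,\qquad p'=-H_\zeta,\qquad(\zeta,p)(0)=(0,p_0).\tag{2.5}$$

Suppose that $F_x(0)\ne0$ and that $x\in C^1$ with $x(0)=x'(0)=0$. For small $|t|$ we can choose a $C^1$ symmetric matrix $W(t)$, and then define $\Lambda(t)$, so that along (2.5)
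$$WF_x=-H_{x\zeta},\qquad W'+WF_\zeta+F_\zeta^\top W+H_{\zeta\zeta}=\Lambda.\tag{2.6}$$
The second relation is the second order dual equation of [10, 15] with a source term. Differentiating the first relation shows that $\Lambda(F_x,F_x)$ at $t=0$ equals
$$\kappa:=H_{\zeta\zeta}(F_x,F_x)-2H_{x\zeta}\cdot F_\zeta F_x+H_{x\zeta}\cdot DF_x-F_x\cdot DH_{x\zeta},\tag{2.7}$$
evaluated at $(0,p_0)$. This number does not depend on $x(\cdot)$ or $W$.

### 2.3. Two useful lemmas

**Lemma 2.1.** *Let $\gamma:[s_3,s_4]\to M$ be a unit speed horizontal curve of corank one, contained in a chart, with $\mathbf h(s_3)\ne0$. For small $y\in\mathbb R^n$, the point $\gamma(s_3)+y$ can be joined to $\gamma(s_4)$ by a horizontal curve of length at most*
$$s_4-s_3+C\big(|y|^2+|\langle\lambda(s_3),y\rangle|\big)^{1/3}.$$

**Proof.** Let $G(a)$ be the initial point of the trajectory with control $u+\sum_{j<n}a_jv_j$ that ends at $\gamma(s_4)$. Choose the bounded functions $v_j$ so that $dG(0)$ maps onto $\ker\lambda(s_3)$. Choose $i$ with $h_{i12}(s_3)\ne0$.

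The usual double commutator of flows with time $\sigma^{1/3}$ has length $10|\sigma|^{1/3}$ and moves a point by $\sigma X_{i12}+O(|\sigma|^{4/3})$. Applying it to $G(a)$ gives a continuous map
$$\Phi(a,\sigma)=\gamma(s_3)+dG(0)a+\sigma X_{i12}(\gamma(s_3))+O(|a|^2+|a||\sigma|+|\sigma|^{4/3}),$$
whose linear part is invertible. By Brouwer's theorem, $\Phi(a,\sigma)=\gamma(s_3)+y$ has a solution with $|a|+|\sigma|\le C|y|$. Pairing with $\lambda(s_3)$ gives $|\sigma|\le C(|y|^2+|\langle\lambda(s_3),y\rangle|)$. The resulting curve has length at most $s_4-s_3+C|a|+10|\sigma|^{1/3}$. $\Box$

For a bounded measurable $u$ and an interval $I$, let $\theta(I)$ and $\beta(I)$ be the distances in $L^2(I,ds/|I|)$ from $u$ to the constant maps and to the affine maps, respectively.

**Lemma 2.2.** *Let $\mathcal I$ consist of all subintervals of a bounded interval, or of all those containing a given point. Let $0<\alpha\le1/2$. If $\beta(I)\le\theta(I)/64+C|I|^\alpha$ on $\mathcal I$, then $\theta(I)\le C'|I|^\alpha$ on $\mathcal I$.*

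**Proof.** Let $I'\subset I$ with $|I'|=|I|/16$. Comparing $u$ with its best affine approximation on $I$ gives $\theta(I')\le\theta(I)/16+4\beta(I)$. Hence
$$|I'|^{-\alpha}\theta(I')\le\tfrac12|I|^{-\alpha}\theta(I)+16C,$$
and iteration proves the claim. $\Box$

## 3. Statement of the main results

### 3.1. Regularity for generic distributions

We use the following assumption.

**(C1)** Every unit speed horizontal curve with an abnormal lift has corank one, and $\mathbf h\ne0$ almost everywhere along the lift.

Chitour, Jean and Trélat [9] proved that (C1) holds on an open and dense set of rank two distributions. In their terminology, every nontrivial singular curve has corank one and minimal order.

**Theorem 3.1.** *Assume (C1). For every smooth metric on $\Delta$, every minimizer $\gamma$ is of class $C^{1,1/4}$ up to its endpoints. Moreover, at every $s_0$, in local coordinates,*
$$\gamma(s)=\gamma(s_0)+(s-s_0)\dot\gamma(s_0)+O(|s-s_0|^{3/2}).\tag{3.1}$$

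### 3.2. Nonsmooth minimizers and their stability

The next assumptions concern a normal form (2.4) and a point $(0,p_0)$. They do not involve the metric.

**(C2)** $F_x\ne0$, $\psi_{xx}\ne0$, and $\psi=\psi_x=D\psi=D\psi_x=D^2\psi=0$.

**(C3)** (Cusp) $D^3\psi\ne0$. We then rescale $p_0$ and $t$ so that $\psi_{xx}=2$ and $D^3\psi=-6$.

**(C4)** (Tacnode) $D^3\psi=0$ and $\kappa\ne0$. We then rescale $p_0$ and $x$ so that $\psi_{xx}=2$ and $\kappa=12$. With $b=\frac12D^2\psi_x$ and $c=\frac1{24}D^4\psi$, we require that $a^2+(b-1)a+c$ have real roots $a_-<a_+$. We put $\delta=a_+-a_-$.

**Theorem 3.2.** *Assume (C2) and (C3). There is a horizontal curve from the origin of the form $x=t^{3/2}+O(t^2)$, $t\ge0$, with the following property. For every smooth metric and all sufficiently small $T$, its arc $0\le t\le T$ is the unique minimizer between its endpoints.*

**Theorem 3.3.** *There is an absolute constant $\delta_0\in(0,1/5)$ such that the following holds under (C2) and (C4) with $\delta<\delta_0$. On each side of $t=0$ there are two horizontal curves from the origin of the form $x=a_\pm t^2+O(|t|^{5/2})$. Join either curve on the left to either curve on the right. For every smooth metric and all sufficiently small $T$, the arc $|t|\le T$ is the unique minimizer between its endpoints.*

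Along these curves, arc length is asymptotic to a positive multiple of $t$. Hence in Theorem 3.2 the remainder in (3.1) is not $o(|s-s_0|^{3/2})$ at the initial point. In Theorem 3.3, different roots on the two sides give a minimizer that is not $C^2$ at an interior point, and the two continuations of one left half give branching minimizers.

**Theorem 3.4.** *(i) Let $n\ge4$, and suppose that $M$ carries a rank two distribution. There is a nonempty open set of rank two distributions, each of which satisfies the hypotheses of Theorem 3.2 at some point and those of Theorem 3.3 at some point.*

*(ii) Let $n=3$. For a generic rank two distribution and every smooth metric, all minimizers are smooth.*

**Remark 3.1.** Together with [9], these results show that generic minimizers are $C^1$ for all $(m,n)$, and that generic smoothness holds exactly when $m\ge3$ or $n=3$. For $n\ge4$, the order in (3.1) cannot be improved on any dense set of structures. We do not claim that the uniform exponent $1/4$ is optimal; the best one lies in $[1/4,1/2]$. Nor do we treat $C^1$ regularity without (C1). Part (ii) is included for completeness and reflects the picture of Zelenko and Zhitomirskii [21].

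## 4. Two illustrative examples

In both examples $\zeta=(y,z)$, $p=(p_y,p_z)$ and $p_0=(0,1)$.

**Example 4.1.** Let
$$dy=x\,dt,\qquad dz=(x^3/3-t^3x)\,dt .$$
Then $\psi=p_y+p_z(x^2-t^3)$, and (C2) and (C3) hold. The curve of Theorem 3.2 is
$$t\mapsto\big(t,\ t^{3/2},\ \tfrac25t^{5/2},\ -\tfrac4{33}t^{11/2}\big).$$
Since $[g,[g,[g,f]]]=2\partial_z$, the step is at most four. So the $C^1$ theorem of [3] cannot be improved beyond $C^{1,1/2}$.

**Example 4.2.** *Let $0<\delta<\delta_0$, $c=(1-\delta^2)/4$, and*
$$dy=x\,dt,\qquad dz=\big(x^3/3+ct^4x+6y^2+zx^2/2\big)\,dt .$$
*Then (C2) and (C4) hold, with $a_\pm=(1\pm\delta)/2$. Moreover, with $D_v=D+v\partial_x$, the map*
$$\Psi(t,x,\zeta,p,v)=(\psi,\ \psi_x,\ D_v\psi,\ D_v\psi_x,\ D_v^2\psi,\ D_v^3\psi)\tag{4.1}$$
*is a submersion at $(0,p_0,0)$.*

**Proof.** Let $\mathfrak m$ be the ideal generated by $x,y,z,v$. The derivation $D_v$ preserves $\mathfrak m$, and therefore $\mathfrak m^2$. Also $D_vp_y=-12p_zy$ and $D_vp_z\in\mathfrak m^2$. Since $\psi=p_y+p_z(x^2+zx+ct^4)$, the components of $\Psi$ are, modulo $\mathfrak m^2$,
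$$p_y+cp_zt^4,\qquad p_z(2x+z),\qquad p_z(4ct^3-12y),$$
$$p_z(2v+ct^4x),\qquad p_z(12ct^2-12x),\qquad p_z(24ct-12v).$$
They vanish at $(0,p_0,0)$. Their differentials there are
$$dp_y,\quad 2dx+dz,\quad -12dy,\quad 2dv,\quad -12dx,\quad 24c\,dt-12dv,$$
which are independent. At the same point $F_x=\partial_y$, $\psi_{xx}=2$, $D^2\psi_x=0$, $D^4\psi=24c$ and $\kappa=H_{yy}=12$. $\Box$

## 5. Variations of Trajectories

### 5.1. Needle variation

Let $\gamma$ be a unit speed trajectory of (1.1) in a chart, with control $u$ and abnormal lift $\lambda$. Let $I=[s_1,s_2]$ have small length $r$, and write $\theta=\theta(I)$, $\beta=\beta(I)$. On $I$ we replace $u$ by its $L^2$ projection $v$ onto the affine maps.

**Proposition 5.1.** *Let $q$ be the trajectory with control $v$ and $q(s_1)=\gamma(s_1)$. Its length on $I$ is at most $r-\beta^2r/2$, and $y=q(s_2)-\gamma(s_2)$ satisfies*
$$|y|^2+|\langle\lambda(s_2),y\rangle|\le C\beta^2r^3\big(|\mathbf h(s_2)|+r|S(s_2)|+r^2+r\theta^2\big).\tag{5.1}$$

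**Proof.** The length is $\int_I|v|\le\frac12\int_I(1+|v|^2)=r-\beta^2r/2$.

For $\tau\in[0,1]$ put
$$u^\tau=u+\tau(v-u),\qquad w(s)=\int_{s_1}^s(v-u),\qquad A^\tau=u_1^\tau w_2-u_2^\tau w_1 .$$
The controls $u^\tau$ are uniformly bounded, and $|w|\le\beta r$. Since $v-u$ is orthogonal to affine maps, $w(s_2)=0$ and $\int_Iw=0$. So we may subtract the mean of $u$ from $u^\tau$ in $\int_IA^\tau$, which gives $|\int_IA^\tau|\le\theta\beta r^2$. Also $|A^\tau|\le C\beta r$. With $\epsilon=\beta r^2(\theta+r)$, every Lipschitz function $\chi$ therefore satisfies
$$\Big|\int_IA^\tau\chi\Big|\le C\epsilon\,(\sup|\chi|+\operatorname{Lip}\chi).\tag{5.2}$$

Consider, on any manifold, solutions of $\dot z=u_1^\tau Y_1+u_2^\tau Y_2$ whose value at $s_*\in\{s_1,s_2\}$ does not depend on $\tau$. Let $P^\tau_{\sigma,s}$ be the flow. Variation of constants and an integration by parts give
$$\partial_\tau z^\tau(s)=\sum_iw_i(s)Y_i(z^\tau(s))-\int_{s_*}^sA^\tau(\sigma)\,dP^\tau_{\sigma,s}[Y_1,Y_2](z^\tau(\sigma))\,d\sigma.\tag{5.3}$$
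We use this formula twice.

First apply it to the trajectories $q^\tau$ of (1.1) issuing from $\gamma(s_1)$. By (5.2), $|q^\tau(s_2)-\gamma(s_2)|\le C\epsilon$. Let $\lambda^\tau$ be the lift of $q^\tau$ whose components at $s_2$ are those of $\lambda(s_2)$. Then
$$\langle\lambda(s_2),y\rangle=-\int_0^1\!\!\int_IA^\tau\,h_{12}(\lambda^\tau)\,ds\,d\tau.\tag{5.4}$$
Let $\mu^\tau$ solve (2.1) with control $u^\tau$ and $\mu^\tau(s_2)=\lambda(s_2)$. Then $|\lambda^\tau-\mu^\tau|\le C\epsilon$ on $I$. Hence $h_{12}(\lambda^\tau)-h_{12}(\mu^\tau)$ and its $s$-derivative are $O(\epsilon)$. By (5.2), replacing $\lambda^\tau$ by $\mu^\tau$ changes (5.4) by $O(\epsilon^2)$.

Now apply (5.3) to $\mu^\tau$, with $Y_i=\vec h_i$ and $s_*=s_2$. Since $dh_{12}(\vec h_{12})=0$, we have $dh_{12}(dP^\tau_{\sigma,s}\vec h_{12})=O(r)$. Thus
$$\partial_\tau h_{12}(\mu^\tau)=w\cdot\mathbf h(\mu^\tau)+O(\beta r^3).$$
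Integrating $\dot{\mathbf h}=Su^\tau$ from $s_2$ gives $|\mathbf h(\mu^\tau)|\le CB$, where $B=|\mathbf h(s_2)|+r|S(s_2)|+r^2$. As $h_{12}(\mu^0)=0$, it follows that $|h_{12}(\mu^\tau)|\le C\beta rB$. So (5.4) is $O(\beta^2r^3B+\epsilon^2)$, which proves (5.1). $\Box$

### 5.2. Variation of a degenerate abnormal curve

Assume (C2). Put $(a,\nu)=(1,3/2)$ under (C3). Put $(a,\nu)=(a_\pm,2)$ under (C4), and assume $\delta<1/5$. Note that $2a_\pm+b=1\pm\delta$.

**Lemma 5.1.** *On some interval $[0,T_0]$, and under (C4) also on $[-T_0,0]$, there is a continuous function $\bar x$, smooth for $t\ne0$, such that $\psi=0$ along (2.5) and*
$$\bar x(t)=a|t|^\nu+O(|t|^{\nu+1/2}).$$
*This expansion may be differentiated twice. Along the solution, $\psi_x=2t^{3/2}+O(t^2)$ under (C3), and $\psi_x=(1\pm\delta)t^2+O(|t|^{5/2})$ under (C4).*

**Proof.** We treat $t\ge0$; the other side is identical. Write $Z=(\zeta,p)$, and let $Z_0$ solve (2.5) with $x\equiv0$. If $|x(t)|\le(|a|+1)t^\nu$, then
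$$Z-Z_0=(\zeta_1,p_1)+O(t^{2\nu+1}),$$
where $(\zeta_1,p_1)=O(t^{\nu+1})$ solves the linearized system.

Take $W$ and $\Lambda$ along $Z_0$, and put $\pi=p_1-W\zeta_1$. By (2.6),
$$\pi'=-F_\zeta^\top\pi-\Lambda\zeta_1,\qquad\psi_\zeta\cdot\zeta_1+\psi_p\cdot p_1=F_x\cdot\pi .$$
Also $\zeta_1=F_x(0)\int_0^tx+O(t^{\nu+2})$. Write $b=\frac12D^2\psi_x$ in both cases. For $|y|\le(|a|+1)t^\nu$, Taylor's formula gives
$$\psi(t,y,Z(t))=\psi(t,0,Z_0(t))+bt^2y+y^2-\kappa\int_0^t(t-\sigma)x(\sigma)\,d\sigma+O(t^{2\nu+1}),\tag{5.5}$$
$$\psi_x(t,y,Z(t))=bt^2+2y+O(t^{\nu+1}).\tag{5.6}$$

Let $\mathcal K$ be the set of continuous $x$ with $|x-at^\nu|\le K_0t^{\nu+1/2}$ on $[0,T_0]$, where $K_0\sqrt{T_0}\le1/2$. For $x\in\mathcal K$, evaluate (5.5) at $y=at^\nu\pm K_0t^{\nu+1/2}$.

- Under (C3), it equals $y^2-t^3+O(t^{7/2})$, with a constant independent of $K_0$. It has the sign $\pm$ if $K_0$ is large.
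- Under (C4), take $K_0=1$. The terms in $t^4$ cancel, and (5.5) differs from $\pm(2a+b)t^{9/2}$ by at most $\frac{16}{21}t^{9/2}+O(t^5)$. It has the sign $\pm$, since $2a+b>\frac45>\frac{16}{21}$.

For small $T_0$, (5.6) is positive between these two values of $y$. So there is a unique root $\hat x(t)$ between them. The map $x\mapsto\hat x$ is continuous from $\mathcal K$ to itself. By the implicit function theorem its image is uniformly Lipschitz away from $0$. The image is also uniformly small near $0$, and hence relatively compact. Schauder's theorem gives a fixed point $\bar x$. It is smooth for $t>0$, because there it is locally a smooth function of $(t,Z)$.

Differentiating $\psi=0$ gives
$$\psi_x\bar x'=-D\psi,\qquad\psi_x\bar x''=-(D^2\psi+2\bar x'D\psi_x+\bar x'^2\psi_{xx}).$$
Expand at $(t,0,Z_0(t))$, using (C2), (C3) or (C4), and $Z-Z_0=\mathrm{const}\cdot t^{\nu+1}+O(t^{\nu+3/2})$. The first right side is $\mathrm{const}\cdot t^{2\nu-1}+O(t^{2\nu-1/2})$. By (5.6), $\bar x'=\mathrm{const}\cdot t^{\nu-1}+O(t^{\nu-1/2})$.

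The second right side is then $\mathrm{const}\cdot t^{2\nu-2}+O(t^{2\nu-3/2})$, so $\bar x''=\mathrm{const}\cdot t^{\nu-2}+O(t^{\nu-3/2})$. Integration identifies the constants. $\Box$

Under (C3), extend $\bar x$ by zero to $t<0$. There $\psi=O(|t|^3)$ and $\psi_x=O(t^2)$. Under (C4), choose one solution on each side. In both cases $\bar x\in C^1$. Write $\bar q(t)=(t,\bar x(t),\bar\zeta(t))$, and take $p,W,\Lambda$ along $\bar q$.

**Proposition 5.2.** *Let $q(s)=(t(s),x(s),\zeta(s))$ be a horizontal curve near the origin with both endpoints on $\bar q$. The function $t(s)$ need not be monotone. Put $\xi=x-\bar x(t)$ and $\eta=\zeta-\bar\zeta(t)$. Then $\int R\,\dot t\,ds=0$, where*
$$R=\psi\xi+\tfrac12\psi_x\xi^2+\tfrac16\psi_{xx}\xi^3+\tfrac12\Lambda(\eta,\eta)+O(\xi^4+\xi^2|\eta|+|\xi||\eta|^2+|\eta|^3),\tag{5.7}$$
*and the coefficients are evaluated on the reference solution at $t(s)$.*

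**Proof.** We have $\dot\eta=(F(q)-F(\bar q))\dot t$. Therefore the derivative of $p\cdot\eta+\frac12W(\eta,\eta)$ is $R\dot t$, with
$$R=p\cdot(F(q)-F(\bar q))-H_\zeta\cdot\eta+\tfrac12W'(\eta,\eta)+W\big(\eta,F(q)-F(\bar q)\big).$$
Taylor's formula and (2.6) give (5.7); in particular, the terms in $\xi\eta$ cancel. Finally, $\eta$ vanishes at both endpoints. $\Box$

## 6. Proof of the Main Results

### 6.1. Proof of Theorem 3.1

We may assume that $\gamma$ has an abnormal lift. Fix $s_0$.

**Step 1.** We derive an inequality for the excess. After reversing orientation if necessary, choose a short interval $[s_3,s_4]$ to the right of $s_0$, in the same chart, with $\mathbf h(s_3)\ne0$. By (C1), Lemma 2.1 applies to it.

Let $I=[s_1,s_2]$ lie in a small neighborhood of $s_0$. Perform the variation of Proposition 5.1, and then use the control $u$ on $[s_2,s_3]$. The flow is smooth in the initial point, and its differential preserves the pairing with $\lambda$. So the error at $s_3$ still obeys the bound (5.1). Correct it by Lemma 2.1.

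By minimality, the cost of the correction is at least the gain $\beta^2r/2$. Cubing this inequality gives
$$\beta^4\le C\big(|\mathbf h(s_2)|+r|S(s_2)|+r^2+r\theta^2\big).\tag{6.1}$$

**Step 2.** We prove Hölder continuity of $u$. Let $K$ be large. Suppose first that $\min_I|\mathbf h|>Kr$, and let $\Omega$ be the oscillation of $\dot u$ on $I$. By (2.3),
$$\Omega\le CK^{-1}(1+\max_I|\dot u|).$$
On $I$, the map $u$ is within $r\Omega$ of each of its first order Taylor polynomials. Hence $\beta\le r\Omega$ and $r\max_I|\dot u|\le\sqrt{12}\,(\theta+r\Omega)$. For a large fixed $K$, these inequalities give $\beta\le(\theta+r)/64$.

If instead $\min_I|\mathbf h|\le Kr$, then (6.1) gives $\beta\le Cr^{1/4}$.

Lemma 2.2 now yields $\theta(I)\le C|I|^{1/4}$ for all intervals near $s_0$. By Campanato's characterization of Hölder functions, $u\in C^{0,1/4}$ near $s_0$. By compactness, $\gamma\in C^{1,1/4}$.

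**Step 3.** We prove (3.1). Take $s_0=0$, rotate the frame so that $u(0)=(1,0)$, and put $Y(s)=\int_0^su$. It suffices to show that $Y(s)=su(0)+O(|s|^{3/2})$. This is clear if $\mathbf h(0)\ne0$, so let $\mathbf h(0)=0$.

Suppose that $S(0)=0$. On intervals containing $0$ we have $|S|\le Cr$ and $|\mathbf h|\le Cr^2$. Then (6.1) gives $\beta^4\le C(r^2+r\theta^2)$, whence $\beta\le\theta/64+Cr^{1/2}$. By Lemma 2.2, $\theta\le Cr^{1/2}$. So the means of $u$ on $[0,s]$ and $[0,s/2]$ differ by $O(|s|^{1/2})$. Summing over dyadic scales proves the claim.

Suppose that $S(0)=(S_{ij})\ne0$. By Step 2,
$$Y_1=s-\tfrac12\int_0^s|u-u(0)|^2=s+O(|s|^{3/2}),\qquad Y_2=o(s).$$
By (2.2), $\mathbf h=S(0)Y+O(s^2)$, and therefore
$$0=\int_0^s\mathbf h\cdot u=\tfrac12S(0)(Y,Y)+O(|s|^3).$$
It follows that $S_{11}=0$ and $Y_2(2S_{12}Y_1+S_{22}Y_2)=O(|s|^3)$. If $S_{12}\ne0$, then $Y_2=O(s^2)$. Otherwise $S_{22}\ne0$, and $Y_2=O(|s|^{3/2})$. $\Box$

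### 6.2. Proofs of Theorems 3.2 and 3.3

Multiply the metric by a constant so that $|f|=1$ at the origin. Let $q(s)$ be a unit speed horizontal curve with the same endpoints as the reference arc and no greater length. Choose the parameter so that $t(0)=0$; in the cusp case, let $s=0$ be the initial time. Then $|t|\le C|s|$ and $|s|+|\xi|+|\eta|\le CT$.

We extend $\xi$ by zero and write $\|\cdot\|$ for the $L^2(ds)$ norm. The symbol $o(\cdot)$ refers to $T\to0$, uniformly over all such curves $q$.

**Step 1.** We collect estimates common to both cases. Define $\ell(t)>0$, $k(t)$ and $d(t)>0$ by writing the metric at $\bar q(t)$ as
$$|\alpha_1(f+\bar x'g)+\alpha_2g|^2=(\ell\alpha_1+k\alpha_2)^2+d^2\alpha_2^2 .$$
Put $d_0=d(0)$. Since $k$ is the derivative of $\alpha\mapsto|f+\alpha g|$ at $\alpha=\bar x'$, there is a constant $k_0$ such that
$$k'=\big(d_0^2+O(\sqrt{|t|})\big)\bar x''+k_0+o(1)\qquad(t\ne0).\tag{6.2}$$

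Along $q$, define a bounded function $e\ge0$ and a number $E=o(1)$ by
$$e^2=(1-\ell\dot t-k\dot\xi)^2+d^2\dot\xi^2,\qquad E=\|e\|/d_0 .$$
If $E=0$, then $\xi=0$, $\eta=0$ and $\ell\dot t=1$, so $q$ is the reference arc. We assume $E>0$ and seek a contradiction. The definition gives
$$\|\dot\xi\|\le(1+o(1))E,\qquad|\dot t-1|\le Ce+o(1),\qquad|t-s|\le o(|s|)+CE\sqrt{|s|}.\tag{6.3}$$

Comparing the metrics at $q$ and $\bar q(t)$, we find a constant $c_0$ such that
$$(\ell\dot t+k\dot\xi)^2+d^2\dot\xi^2=1+2c_0\xi+O(|\eta|+|\xi|e)+o(|\xi|).$$
Gronwall's inequality from the endpoints gives $|\eta(s)|\le C\int_s^\infty|\xi|$ for $s\ge0$, and $|\eta(s)|\le C\int_{-\infty}^s|\xi|$ for $s\le0$. With Hardy's inequality,
$$\sup|\eta|\le C\int|\xi|,\qquad\|\eta\|\le C\|s\xi\|.\tag{6.4}$$
The integral $\int\ell\dot t\,ds$ is the length of the reference arc, so $\int(1-\ell\dot t)\le0$. Expanding $e^2$ now yields
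$$\tfrac12d_0^2E^2\le-\int k\dot\xi+c_0\int\xi+C\int|\xi|e+o\Big(\int|\xi|\Big).\tag{6.5}$$

Define $r=o(1)$ by $E=3r$ in the cusp case and by $E=r^{3/2}$ in the tacnode case. Put
$$\omega=|s|+r,\qquad N=\int\omega^\nu\xi^2,\qquad N_*=N+r^{3\nu+1}.$$
By (6.3), $|t-s|=o(\omega)$. Integrating the derivative of $\omega^\nu\xi^2$ gives $\sup\omega^\nu\xi^2\le C(N/r+E\sqrt N)$. In both cases $E^2=o(r)$ and $E^6=o(r^{3\nu+1})$. So the Cauchy–Schwarz inequality gives
$$\int\omega^\nu\xi^2|\dot t-1|\le o(N)+C\big(Er^{-1/2}N+E^{3/2}N^{3/4}\big)=o(N_*).\tag{6.6}$$
This estimate accounts for any loops or backward motion of $q$.

**Step 2.** We treat the cusp. Since $\xi(0)=0$,
$$|\xi|\le Cs,\qquad|\xi|\le(3+o(1))r\sqrt s\le C\omega^{3/2}.\tag{6.7}$$
Let $t_\pm$ be the positive and negative parts of $t$. By Lemma 5.1 and (5.7),
$$R=t_+^{3/2}\xi^2+\tfrac13\xi^3+O(s^2\xi^2+|\eta|^2+t_-^3|\xi|).$$
The first two error terms integrate to $o(N)$, by (6.4). By (6.3), $t<0$ only for $s\le Cr^2$, so the last one integrates to $O(r^{10})$. Proposition 5.2, (6.6) and (6.7) give
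$$\int\big(s^{3/2}\xi^2+\tfrac13\xi^3\big)=o(N_*),\qquad\text{and hence}\qquad\int s^{1/2}(s-r)\xi^2\le o(N_*).$$
Using (6.7) on $[0,r]$, we obtain
$$\tfrac12\int_{2r}^\infty s^{3/2}\xi^2\le9r^2\int_0^rs^{3/2}(r-s)\,ds+o(N_*)=\tfrac{36}{35}r^{11/2}+o(N_*).$$
The interval $[0,2r]$ contributes $O(r^{11/2})$ to $N$. Consequently $N_*=O(r^{11/2})$. By Cauchy–Schwarz,
$$\int_{2r}^\infty s^{-1/2}|\xi|\le\Big(\tfrac{72}{35}\cdot\tfrac1{3\sqrt2}+o(1)\Big)^{1/2}r^2\le0.7\,r^2,\qquad\int|\xi|+\int_{2r}^\infty s^{-1/2}|\xi|e=O(r^{5/2}).\tag{6.8}$$

It remains to estimate $\int k\dot\xi$. Let $L$ be the length of $q$, and put $s_*=\min(2r,L)$. Subtracting a constant from $k$ and integrating by parts on $[s_*,L]$, we get
$$\int k\dot\xi=\int_0^{s_*}\big(k(t(s))-k(t(s_*))\big)\dot\xi-\int_{s_*}^Lk'(t)\,\dot t\,\xi .$$
By (6.2), $k(t)=k(0)+\frac32d_0^2\sqrt{t_+}+O(|t|)$. On $[0,s_*]$ we have $\sqrt{t_+}=\sqrt s+o(\sqrt r)$. Also $\int_0^{s_*}(\sqrt{s_*}-\sqrt s)^2ds=s_*^2/6$. So the first term has modulus at most
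$$\tfrac32d_0^2\cdot\tfrac{2r}{\sqrt6}\cdot3r+o(r^2)\le3.7\,d_0^2r^2 .$$
For $s\ge2r$ we have $k'(t)=(\frac34d_0^2+o(1))s^{-1/2}$. By (6.3) and (6.8), the second term has modulus at most $0.6\,d_0^2r^2$.

Thus (6.5) becomes $4.5\,d_0^2r^2\le4.3\,d_0^2r^2+O(r^{5/2})$. This is impossible for small $T$, and Theorem 3.2 follows.

**Step 3.** We treat the tacnode. Here $K$ denotes absolute constants. The inequalities $\|\xi\|^2\le2\|s\xi\|\|\dot\xi\|$ and $\sup\xi^2\le2\|\xi\|\|\dot\xi\|$, together with Cauchy–Schwarz, give
$$r^2\|\xi\|^2\le KN^{1/2}r^{7/2},\qquad\int|\xi|^3\le KN^{5/8}r^{21/8},\qquad\int|\xi|\le\sqrt{2N/r}.\tag{6.9}$$
In particular $\int\xi^4=o(N_*)$. With (6.4), this shows that the remainder in (5.7) integrates to $o(N_*)$. Moreover,
$$\int|\xi|^3e\le CE^2\|\xi\|^2\le CrN,\qquad\int|\eta|^2e\le CE\,\|\eta\|\sup|\eta|\le CrN .$$
By these bounds and (6.6), we may replace $\dot t$ by $1$ in Proposition 5.2 at a cost $o(N_*)$.

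Decompose $\eta=\eta_1F_x(0)+\eta^\perp$ orthogonally. From
$$\dot\eta=\big(F_x(0)\xi+O(|s\xi|+\xi^2+|\eta|)\big)\dot t\tag{6.10}$$
we get $\|\eta^\perp\|^2=o(N_*)$. Since $\Lambda$ is continuous and $\kappa=12$,
$$\int\Lambda(\eta,\eta)=12\|\eta_1\|^2+o(N_*)\ge-o(N_*).$$
Along the reference curve, $\psi=0$, $\psi_x\ge\frac23t^2$ and $\psi_{xx}=2+o(1)$. Proposition 5.2 therefore gives $\int s^2\xi^2\le\int|\xi|^3+o(N_*)$. By (6.9),
$$N\le K\big(N^{5/8}r^{21/8}+N^{1/2}r^{7/2}\big)+o(N+r^7).$$
Hence $N\le Kr^7$. It follows that, for an absolute constant $K_1$,
$$\int|\xi|\le K_1r^3,\qquad\int|\xi|e=O(r^4).$$
Integrating (6.10) over the whole curve then gives $\int\xi=o(r^3)$.

In the present case $k$ is Lipschitz, so $-\int k\dot\xi=\int k'\dot t\,\xi$. Also $|\bar x''-(a_++a_-)|\le\delta+o(1)$. By (6.2), $k'$ stays within $d_0^2\delta+o(1)$ of a constant. So (6.5) becomes
$$\tfrac12d_0^2r^3\le d_0^2\,\delta K_1r^3+o(r^3).$$
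This is impossible for small $T$ if $\delta<\delta_0:=\min\{1/6,\,1/(4K_1)\}$. Theorem 3.3 follows. $\Box$

### 6.3. Proof of Theorem 3.4

(i) Take Example 4.2, adding equations $d\zeta_j=0$ if $n>4$. Given a rank two distribution on $M$, choose a chart in which it agrees with this model at the origin. Near the origin both are graphs over the same plane. A cut-off function therefore produces a distribution on $M$ that equals the model near the origin.

Any sufficiently close distribution has a section close to $\partial_x$. Straightening it by a diffeomorphism close to the identity gives a normal form (2.4) whose $F$ is close to that of the model. The corresponding map (4.1) is $C^1$-close to a submersion. So, near $(0,p_0,0)$, it takes the value $0$ and also values $(0,\dots,0,\sigma)$ with small $\sigma\ne0$.

At such a point, translate the coordinates and replace $x$ by $x-vt$. This preserves the form (2.4) and turns $D_v$ into $D$. For $\sigma\ne0$ we obtain (C2) and (C3). For $\sigma=0$ we obtain (C2) and (C4) with a gap in $(0,\delta_0)$, since $F_x$, $\psi_{xx}$, $\kappa$, $b$ and $c$ vary continuously.

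(ii) For $n=3$, the annihilator of $\Delta$ is a line. In a frame $X_i=\partial_i+F_i\partial_3$, the equations $h_{12}=0$, $\mathbf h=0$, $\det S=0$ read
$$\mu=X_1\mu=X_2\mu=\det(X_iX_j\mu)=0,\qquad\mu=X_1F_2-X_2F_1 .$$
A change of frame multiplies $\mu$ by a nonvanishing function and preserves these equations. The $2$-jet of $\mu$ can be varied freely, so they define a closed algebraic set of jets of codimension four. By Thom's transversality theorem, a generic distribution avoids this set. We may also assume (C1).

Let $\gamma$ be a minimizer with an abnormal lift, and suppose $\mathbf h(s_0)=0$. By Theorem 3.1, $u$ is continuous. Since $\dot{\mathbf h}(s_0)=Su\ne0$, the zero $s_0$ is isolated. By (2.2), $S(u,u)=0$ at $s_0$, so $\det S<0$.

On each side of $s_0$, the lift is a reparametrized orbit of $V=h_{212}\vec h_1-h_{112}\vec h_2$. Near $\lambda(s_0)$, the zeros of $V$ form the codimension two manifold $\{\mathbf h=0\}$, with normal eigenvalues $\pm\sqrt{-\det S}$. For a normally hyperbolic manifold of equilibria, an orbit converging to one of its points lies in the strong stable or strong unstable manifold of that point [12]. Here these are two smooth curves with distinct tangents.

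Since $\lambda$ is $C^1$, both halves lie on the same one of these curves. Its projection to $M$ is immersed, so $\gamma$ is smooth at $s_0$. $\Box$
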